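# Pyramidal blow-up surfaces with an isolated characteristic point for the semilinear wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing wave equation in two and three space dimensions, with an arbitrary power $p>1$. Given any convex polygon or polyhedron circumscribed about the unit ball, we construct a solution whose blow-up surface is asymptotic to the pyramid with this base. The vertex is an isolated characteristic point. Around it the surface is $C^1$ and spacelike, even across the edges, and the solution converges in similarity variables to a single soliton. No symmetry is assumed. Merle and Zaag stated the existence of an isolated characteristic vertex for the square and $p<5$, using a solution which is odd across the edges. We prove that this symmetry makes the edges characteristic. Our solution works differently: all its faces have the same sign, and they are pushed apart by a central soliton of opposite sign.

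## 1. Introduction

We study the equation
$$\partial_t^2u=\Delta u+f(u),\qquad f(u)=|u|^{p-1}u,\quad x\in\mathbb R^N,\quad p>1,\tag{1.1}$$
and we set $a=\frac2{p-1}$. Except in Theorem 2, $N$ is 2 or 3, and smooth compactly supported data are given at $t=-1$. Duhamel's formula then has a unique maximal continuous solution, which is $C^1$. If it is not global, its domain is $D_u=\{-1\le t<T(x)\}$ with $T$ 1-Lipschitz [1].

A point $x_0$ is *non-characteristic* if $D_u$ contains a truncated cone $\{t_0\le t<T(x_0)-\delta_0|x-x_0|\}$ with $\delta_0<1$ and $t_0<T(x_0)$. The other points are *characteristic*, and form a set $\mathcal S$.

In dimension one, Merle and Zaag [16, 17] proved that characteristic points exist, that they are isolated, and that the solution splits there into solitons with alternating signs. Côte and Zaag [8] realized every number of solitons. In higher dimensions this yields characteristic hyperplanes and, by [15], spheres. Most other results for $N\ge2$ concern non-characteristic points [3, 4, 12, 14, 18, 19]. See [21] for a survey.

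The closest work is [20]. For $N=2$ and $p<5$, its Theorem 1 describes a solution which is odd with respect to both bisectrices, and whose blow-up surface is asymptotic to a square pyramid. Part (A) of that theorem asserts that the vertex is an isolated characteristic point. Part (C)(iii) asserts that a nontrivial self-similar profile appears on the bisectrices. Theorem 2 below shows that neither assertion can hold. Our aim is to prove that pyramids with an isolated characteristic vertex nevertheless exist, for all powers and all circumscribed bases.

We use the similarity variables and the solitons
$$w_{x_0}(y,s)=(T(x_0)-t)^au(t,x),\qquad y=\frac{x-x_0}{T(x_0)-t},\qquad s=-\log(T(x_0)-t),$$
$$\kappa(d,y)=\kappa_0\frac{(1-|d|^2)^{a/2}}{(1+d\cdot y)^a},\qquad \kappa_0^{p-1}=a(a+1),\qquad |d|<1.$$
Let $\omega_1,\dots,\omega_k$ be distinct unit vectors of $\mathbb R^N$ whose convex hull has $0$ in its interior. They define a pyramid and its faces:
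$$T_\infty(x)=\min_j\omega_j\cdot x,\qquad \Sigma_j=\{x:\ \omega_j\cdot x=T_\infty(x)\}.$$
The base $\{T_\infty\ge-1\}$ is an arbitrary polytope circumscribed about the unit ball. Let $d_0$, with $|d_0|<1$, be the conformal barycenter of the $\omega_j$ (see [9] and Section 2.1). It satisfies $\sum_j\frac{\omega_j-d_0}{1-d_0\cdot\omega_j}=0$. Put
$$c_*=\frac{2^{2a+1}\Gamma(a+\frac32)}{\sqrt\pi\,\Gamma(a+1)},\qquad c_j=\frac{2(1-d_0\cdot\omega_j)^2}{(ac_*)^{p-1}(1-|d_0|^2)},\qquad d_j(s)=\big(1-c_js^{-(p-1)}\big)\omega_j.$$

**Theorem 1 (A pyramid with an isolated characteristic vertex).** *Let $N\in\{2,3\}$, $p>1$, and let $\omega_1,\dots,\omega_k$ be as above. There is a solution of (1.1) with $C_c^\infty$ data and $T(0)=0$ such that, for some $\delta_0>0$, the following holds.*

**(A) (Isolated characteristic point).** *$\mathcal S\cap B(0,\delta_0)=\{0\}$, and $T$ is $C^1$ on $\{0<|x|<\delta_0\}$.*

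**(B) (Shape of the surface).** *Let $l=|\log|x||$ and $x_j^\perp=x-(\omega_j\cdot x)\omega_j$. As $x\to0$ in $\Sigma_j$,*
$$T(x)=d_j(l)\cdot x+o\big(|x|\,l^{-(p-1)}\big)+o\big(|x_j^\perp|\,l^{-\frac{p-1}2}\big).$$
*If moreover $x/|x|$ stays in a compact subset of the interior of $\Sigma_j$, then $\nabla T(x)-d_j(l)$ is $o(l^{-(p-1)})$ along $\omega_j$ and $o(l^{-\frac{p-1}2})$ in the orthogonal directions.*

**(C) (Blow-up behavior).** *As $s\to\infty$, uniformly for $|y|<1$:*

*(i) $w_0(y,s)=\sum_{j=1}^k(1+o(1))\,\kappa(d_j(s),y)-(1+o(1))\,\kappa(d_0,y)$;*

*(ii) $w_x(y,s)\to\kappa(\nabla T(x),y)$ whenever $0<|x|<\delta_0$.*

For the second result, let $\alpha=a-\frac{N-1}2$ and $\rho=(1-|y|^2)^\alpha$. Let $\mathcal H_0$ be the space with squared norm $\int_{|y|<1}(w^2+|\nabla w|^2-(y\cdot\nabla w)^2)\rho\,dy$.

**Theorem 2 (Hyperplanes of odd symmetry are characteristic).** *Let $N\ge2$ and $1<p<\frac{N+3}{N-1}$.*

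*(i) If $w\in\mathcal H_0$ is a stationary solution in similarity variables which is odd with respect to a hyperplane through $0$, then $w=0$.*

*(ii) If a blow-up solution with data in $H^1\times L^2$ is odd with respect to a hyperplane, then every point of this hyperplane is characteristic.*

*Remark.* Theorem 2 applies to the bisectrices in [20]. It does not contradict the four-soliton behavior constructed there at the origin. For $\omega_j\in\{\pm e_1,\pm e_2\}$, Theorem 1 gives the same limiting pyramid with five solitons, and with the logarithmic exponent $p-1$ in place of $\frac{p-1}2$.

*Remark.* Theorem 1 includes the conformal, superconformal and energy-supercritical powers, since its proof uses no Lyapunov functional. It relies instead on the positivity of the wave propagator, so the case $N\ge4$ remains open. We also make no claim on $\mathcal S$ outside $B(0,\delta_0)$.

*Remark.* Several ideas come from earlier work.

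- Solitons of equal signs attract and solitons of opposite signs repel [16, 7].
- Configurations with one central soliton of opposite sign occur in [8] on the line, and in [6, 11] for the damped Klein–Gordon equation.
- The reduction to a finite-dimensional topological argument follows the scheme of [8, 20].
- Section 2 is in the spirit of inner–outer gluing, and of the improvement of flatness in free boundary problems.
- The use of monotonicity in a cone wider than the light cone is due to Caffarelli and Friedman [3].
- Theorem 2(i) is a hyperbolic version of the argument of Esteban and Lions [10].

The paper is organized as follows.

- In Section 2, we construct the solution in the backward light cone of the origin.
- In Section 3, we follow it outside this cone, up to a thin layer under the pyramid.
- In Section 4, we show that it is monotone in this layer, and we prove Theorem 1.
- In Section 5, we prove Theorem 2.

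A linear estimate is proved in the Appendix.

## 2. Construction of a solution with a prescribed $(k+1)$-soliton behavior

We first replace (1.1) by a system with one unknown for each soliton. We then show that each unknown stays close to a soliton, compute the motion of the parameters, and conclude by a degree argument.

### 2.1. A system for the solitons

We work in $\mathbb R^{1+3}$. If $N=2$, functions are regarded as independent of $x_3$. Everything below inherits this invariance, and the parameters have no third component. In that case $|x|$, closeness to the origin and compactness are understood modulo $x_3$.

We write $X=(t,x)$, $e_0=(1,0)$ and $\langle X,X'\rangle=tt'-x\cdot x'$. "Causal" means future causal. The solid closed backward light cone of $X$ is $J(X)$. A *past set* contains $J(X)$ whenever it contains $X$. The retarded inverse of $\Box=\partial_t^2-\Delta$ is positive and Lorentz invariant:
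$$\Box^{-1}g(X)=\frac1{4\pi}\int_{S^2}\int_0^\infty g\big(X-\lambda(1,\omega)\big)\,\lambda\,d\lambda\,d\omega .\tag{2.1}$$

Let $\mathbb H=\{P:\langle P,P\rangle=1,\ P^0>0\}$, with the distance $\cosh d(P,P')=\langle P,P'\rangle$. A *plane* with *velocity* $P\in\mathbb H$ is a function $L=\ell_P+\text{const}$, where $\ell_P=-\langle P,\cdot\rangle$. The soliton $K_L=\kappa_0L^{-a}$ satisfies $K_L=\Box^{-1}K_L^p$ on $\{L>0\}$. For causal $V\ne0$, and for planes $L,L'$ which are positive at $X$,
$$\Big|\log\frac{\langle P,V\rangle}{\langle P',V\rangle}\Big|\le d(P,P'),\qquad \sup_{J(X)}\Big|\log\frac L{L'}\Big|\le\Big|\log\frac{L(X)}{L'(X)}\Big|+d(P,P').\tag{2.2}$$

Since $k\ge3$, the function $\sum_j\log\langle P,(1,\omega_j)\rangle$ tends to $+\infty$ at infinity on $\mathbb H$. Its minimum point is $\bar P_0=(1,d_0)/\sqrt{1-|d_0|^2}$. With $\varrho_j=\langle\bar P_0,(1,\omega_j)\rangle^{-1}$, the Euler equation reads
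$$\sum_{j=1}^k\varrho_j(1,\omega_j)=k\bar P_0.\tag{2.3}$$

For a large parameter $s_0$ and for $t<0$, put
$$\sigma=s_0+\log^+\frac1{|t|},\qquad \zeta=\frac1a\log(ac_*\sigma),\qquad \zeta_j=\zeta+\log\varrho_j.$$
Let $B_0$ be the boost taking $e_0$ to $\bar P_0$. For $j\ge1$, let $B_j=B_j(\sigma)$ be the boost of rapidity $\zeta_j$ along $\omega_j$. Set $\bar P_j=B_je_0$ and $\bar\ell_j=\ell_{\bar P_j}$. For distinct $i,j\ge1$,
$$d(\bar P_0,\bar P_j)=\zeta+o(1),\qquad d(\bar P_i,\bar P_j)=2\zeta+O(1),\qquad 1-\tanh\zeta_j\sim c_j\sigma^{-(p-1)}.\tag{2.4}$$

The signs are $\theta_0=-1$ and $\theta_1=\dots=\theta_k=1$. Choose a smooth partition of unity $(\chi_j)_{0\le j\le k}$ on $(0,\infty)^{k+1}$, homogeneous of degree $0$, such that $\chi_j=0$ unless $u_j\ge\frac12\max_iu_i$. Define
$$F_j=\theta_j\chi_j\Big(f\Big(\sum_i\theta_iu_i\Big)-\sum_i\theta_iu_i^p\Big).$$
Taylor's formula gives
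$$|F_j|+u_j|\partial_jF_j|\le Cu_j^p\sum_{i\ne j}\min\Big(1,\frac{u_i}{u_j}\Big),\qquad|\partial_iF_j|\le Cu_j^{p-1}\mathbf 1_{u_i\le2u_j},\tag{2.5}$$
$$\Big|F_j-pu_j^{p-1}\sum_{i\ne j}\theta_i\theta_ju_i\Big|\le Cu_j^p\sum_{i\ne j}\Big(\frac{u_i}{u_j}\Big)^{\min(p,2)}.\tag{2.6}$$

Given planes $L_0^0,\dots,L_k^0$, we solve
$$u_j=\Box^{-1}\big(u_j^p+\mathbf 1_{t>-1}F_j\big),\qquad u_j=K_{L_j^0}\ \text{ for }t\le-1.\tag{2.7}$$
Then $u=\sum_j\theta_ju_j$ solves (1.1) for $t>-1$, with the smooth data of $\sum_j\theta_jK_{L_j^0}$.

Let $D$ be the largest open past set on which (2.7) has a continuous positive solution. Truncating the nonlinearity and iterating (2.1) gives the usual facts.

- The solution is $C^1$ and depends continuously on the $L_j^0$.
- If $t_X>-1$ and the $u_j^{\pm1}$ are bounded on $\operatorname{int}J(X)\cap\{t\ge-1\}\subset D$, then $X\in D$.
- Such bounds persist under limits of the $L_j^0$.

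We put $\phi_j=(u_j/\kappa_0)^{-1/a}$. This function is a plane when $u_j$ is a soliton.

### 2.2. The linearized equation around one soliton

Let $L$ be a plane with $L(X)>0$. By a Poincaré transformation and the scaling of (1.1), we may use *normal coordinates* $Y=(-\tau,y)$, in which
$$L=\tau,\qquad\tau(X)=1,\qquad J(X)\subset\mathcal C_1:=\{|y|\le\tau,\ \tau\ge1\}.$$
The soliton is then $K=\kappa_0\tau^{-a}$, and the linearized potential is $\psi=(a+1)(a+2)\tau^{-2}$. The modes generated by the symmetries, and their duals, are
$$Z=\tau^{-a-1}(1,y),\qquad Z^*=\frac{c_*}{4^{a+1}\pi}\,\tau^{-a-1}\Big((\tau^2-|y|^2)^a,\ 2ay(\tau^2-|y|^2)^{a-1}\Big).$$

Fix $\beta=\frac12\min(1,\frac1a)$. For large $\sigma$, we write $g\lesssim g'$ when, on $J(X)$,
$$|g|\le C\varpi^Cg',\qquad\varpi=(\log\sigma+\log\tau)\,\tau^{\sigma^{-\beta}}.$$
Where $\tau$ is bounded, this notation only hides a power of $\log\sigma$.

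To other planes $L_i$, positive on $J(X)$, we associate
$$\mu_i=e^{-d(P_i,P)},\qquad m_i=\frac{\tau}{\tau+L_i},\qquad n_i=1+\frac{m_i}{\mu_i}.$$
We always have $\mu_i\ge\sigma^{-C}$. An *inner region* is a subset of $J(X)$ on which $\tau$ is bounded and the distance to $\partial J(X)$ is bounded below. On such a region $L_i\ge c/\mu_i$, and hence $n_i\le C$.

**Proposition 2.1 (Linear estimate).** *Assume that $q=\Box^{-1}(\psi q+S_0+S)$ on $J(X)$, with $\tau^aq$ bounded. Assume that $S_0$ is defined on $\mathcal C_1$, with $\tau^{a+2}S_0$ bounded, and that*
$$S\lesssim\sum A\,\tau^{-b-2}n_i^{\vartheta}.$$
*Here the sum is finite, and each term has its own $A\ge0$, $i$, $b\in\{a,a+1\}$ and fixed $\vartheta\in[0,b+1)$. Then, for some $\mathbf b\in\mathbb R^4$,*
$$q-\mathcal GS_0-\mathbf b\cdot Z\lesssim\sum A\,\tau^{-a}n_i^{(\vartheta-1)_+}.$$
*The operator $\mathcal G$ is linear. If $S_0$ is homogeneous of degree $-a-2$, then for $r\ge1$,*
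$$r^a\mathcal GS_0(rY)-\mathcal GS_0(Y)=-r^aZ(rY)\cdot\int_{\mathcal C_1\cap\{\tau\le r\}}Z^*S_0.\tag{2.8}$$

*Proof.* See the Appendix. ∎

### 2.3. A modulation technique

Given $X\in D$ with $t<0$ and an index $j$, define coordinates $W=(W_0,W')$ by $Y=X+\phi_j(X)B_j(\sigma(X))W$. The *test ball* is $\{|W-(-2,0)|\le1\}$.

The *tangent plane* $L_j^X$ is the plane such that $\phi_j-L_j^X$ is orthogonal to $1,W_1,W_2,W_3$ in $L^2$ of the test ball. Write its velocity as
$$P_j^X=B_j\big(\sqrt{1+|\xi_j|^2},\,\xi_j\big),\qquad \xi_j=\xi_j(X).$$
The moments against $W'$ determine $\xi_j$ linearly, and the mean then determines the constant. Thus $L_j^X$ is unique and continuous in $X$. It depends on $\phi_j|_{\text{test ball}}$ in a locally Lipschitz way, and it equals $L_j^0$ when $t\le-1$.

On the time axis, set $X_s=(-e^{-s},0)$ for $s\ge0$, so that $\sigma=s_0+s$. Let
$$\xi(s)=\big(\xi_j(X_s)\big)_j,\qquad\nu(s)=\Big(\frac{L_j^{X_s}(0)}{\bar\ell_j(X_s)}\Big)_j.$$
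The initial planes are parametrized by $(\xi(0),\nu(0))$.

Fix $C_*\ge2$ such that $T_\infty(x)\le-2|x|/C_*$. A small $\eta\in(0,\beta)$ is fixed in Section 2.5. A large $M=M(p)>1+2/a$ is fixed in Section 4. The parameter $s_0$ is chosen last.

A point $X\in D$ with $-1\le t<0$ and $|x|\le C_*|t|$ is *admissible* if
$$|\xi(s)|\le\sigma^{-\eta},\quad|\nu(s)|\le\sigma^{-3/4}\qquad\text{for $s=0$ and whenever }X_s\in J(X),\tag{2.9}$$
$$\sigma^{-M}|t|\le\phi_j\le\sigma^M|t|\qquad\text{on }J(X)\cap\{t\ge-1\},\text{ for all }j.\tag{2.10}$$
All points of $J(X)\cap\{t\ge-1\}$ are then admissible.

**Proposition 2.2 (Persistence of the solitons).** *Let $s_0$ be large, let $X$ be admissible, and write $\sigma=\sigma(X)$. For each $j$:*

*(i) We have $|\xi_j(X)|\le C\sigma^{-\eta}$. In normal coordinates for $L_j^X$, with $\mu_i,n_i$ associated to $L_i^X$,*
$$\frac{u_j}{K}-1\lesssim\mathcal E_j:=\sum_{i\ne j}\mu_i^an_i^{(a-1)_+}.$$

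*(ii) For $Y\in J(X)$, the three quantities $|\log(\phi_j/L_j^X)(Y)|$, $d(P_j^Y,P_j^X)$ and $\sup_{J(Y)}|\log(L_j^Y/L_j^X)|$ are at most*
$$C\sigma^{-\beta}\big(\log\sigma+\log(t_Y/t_X)\big).$$

*(iii) We have $\phi_j(X)\le Ce^\zeta|t_X|$. For $Y\in J(X)$ with $t_Y\ge-1$,*
$$\phi_j(Y)\ge\tfrac12\phi_j(X)\ \text{ if }t_Y\ge2t_X,\qquad\phi_j(Y)\ge ce^{-\zeta(Y)}|t_Y|\ \text{ if }t_Y\le2t_X.$$

As soon as all $|\xi_i|\le1$, (2.4) gives $\mu_i^a\le C/\sigma$ and
$$c/\sigma\le\mathcal E_j\le C\sigma^{-2\beta}\ \text{ on }J(X),\qquad\mathcal E_j\le C/\sigma\ \text{ on inner regions}.\tag{2.11}$$

*Proof.* Call a point *flat* if, for all $j$, we have $|\xi_j|\le1$ and
$$|\phi_j-L_j^X|\le\sigma^{-\beta}\phi_j(X)\quad\text{on }\mathcal Q=\{|W'|\le-W_0\le20\}.$$
The points of $J(X)$ with $t\le-1$ are flat. By (2.11), item (i) implies flatness with strict inequalities. Now move $X$ up vertically from time $-1$. By continuity and compactness, it suffices to prove the proposition when all points of $J(X)$ are flat.

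**Step 1: Proof of (ii).** Follow the segment from $X$ to $Y$ by points $Y_0=X,Y_1,\dots$, where $Y_{m+1}$ has $W_0=-1$ in the coordinates of $Y_m$. The last step, which ends at $Y$, may be shorter. Write $t_m$ and $\sigma_m$ for the values of $t$ and $\sigma$ at $Y_m$.

For full steps, flatness gives $1.3\le\phi_j(Y_{m+1})/\phi_j(Y_m)\le4$. By (2.10), consecutive frames $B_j$ differ by $o(1)$. Hence the test ball of $Y_{m+1}$ lies in the set $\mathcal Q$ of $Y_m$.

It follows that consecutive tangent planes have velocities at distance $O(\sigma_m^{-\beta})$. By (2.2), their ratio is $1+O(\sigma_m^{-\beta})$ on $J(Y_{m+1})$. They coincide once $t_m\le-1$. It remains to sum $\sigma_m^{-\beta}$ over the indices with $t_m>-1$.

By (2.10) and the geometric growth of $\phi_j(Y_m)$, at most $C(\sigma''-\sigma'+\log\sigma'')$ of these indices have $\sigma_m\in[\sigma',\sigma'']$. This proves (ii) when $\sigma(Y)\ge\sigma/2$. Otherwise, a dyadic summation bounds the sum by $C\sigma^{1-\beta}$, while $\log(t_Y/t_X)\ge\sigma/2$.

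**Step 2: Proof of (i).** Applying (ii) to the axis point $X'=((1+C_*)t_X,0)\in J(X)$ and using (2.9), we get the bound on $\xi_j$.

By (2.10), each ratio $L_i^X/L_i^X(X)$ agrees with $t/t_X$ on $J(X)$ up to a factor $\sigma^{\pm C}$. So the symbol $\lesssim$ has the same meaning for all the solitons. Item (ii) then gives $(u_i/K_{L_i^X})^{\pm1}-1\lesssim\sigma^{-\beta}$ for all $i$.

In normal coordinates for $L_j^X$, the function $q=u_j-K$ satisfies
$$q=\Box^{-1}\big(\psi q+\mathcal N+\mathbf 1_{t>-1}F_j\big),\qquad\mathcal N\lesssim\tau^{-a-2}\Big(\frac qK\Big)^2,\qquad F_j\lesssim\tau^{-a-2}\sum_{i\ne j}\mu_i^an_i^a,\tag{2.12}$$
where $\mathcal N=u_j^p-K^p-\psi q$. The last bound comes from (2.5) and $m_i\le\mu_in_i$.

Suppose that $q/K\lesssim\mathcal E_j+\varepsilon$ with $\varepsilon\le\sigma^{-\beta}$. Proposition 2.1 and (2.11) give
$$q-\mathbf b\cdot Z\lesssim K(\mathcal E_j+\varepsilon^2).$$
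On the test ball,
$$\phi_j=\tau-\frac{\tau^{a+1}}{a\kappa_0}\,q+O(q^2),\qquad\tau^{a+1}\,\mathbf b\cdot Z=\mathbf b\cdot(1,y).\tag{2.13}$$
The orthogonality conditions defining $L_j^X$ therefore give $|\mathbf b|\le(\sigma^{-1}+\varepsilon^2)(\log\sigma)^C$. Hence $q/K\lesssim\mathcal E_j+\varepsilon^2$. Starting from $\varepsilon=\sigma^{-\beta}$, finitely many repetitions prove (i).

**Step 3: Proof of (iii).** By (ii) and (2.9),
$$\phi_j(X)\le2L_j^X(X')\le C\phi_j(X')\le Ce^\zeta|t_X|.$$
The first lower bound follows from (ii), since $L_j^X\ge L_j^X(X)$ on $J(X)$. For the second, let $Y'$ be the point of $[Y,X]$ at time $t_Y/2$. Item (ii) at $Y'$ gives $\phi_j(Y)\ge\frac12\langle P_j^{Y'},Y'-Y\rangle\ge ce^{-\zeta(Y)}|t_Y|$. ∎

### 2.4. Dynamics of the parameters

**Proposition 2.3 (The reduced system).** *There are $\delta=\delta(p)>0$ and a matrix $\mathcal A$, depending only on $p$ and the $\omega_j$, with the following property. If $X_s$ is admissible and $0\le h\le\min(1,s)$, then*
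$$|\xi(s)-\xi(s-h)|+|\nu(s-h)-e^{-h}\nu(s)|\le\sigma^{-1}(\log\sigma)^C.\tag{2.14}$$
*If moreover $s\ge\sigma^{1/2}$, then*
$$\Big|\xi(s)-\xi(s-h)-\frac h\sigma\mathcal A\xi(s)\Big|\le\frac C\sigma\big(|\xi(s)|^2+\sigma^{-\delta}\big).\tag{2.15}$$

*Proof.* Let $X=X_s$. The test ball of $X_{s-h}$ is an inner region for $X$. There, by Proposition 2.2(i), $\phi_j/L_j^X=1+O(\sigma^{-1}(\log\sigma)^C)$. In normal coordinates the origin is at a bounded distance from $X$, and the frames at $s$ and $s-h$ differ by $O(1/\sigma)$. This gives (2.14). Assume now that $s\ge\sigma^{1/2}$.

**Step 1: The main part of the source.** Let $P_i=P_i^X$ and $\ell_i=\ell_{P_i}$. By (2.9), $L_i^X/\ell_i=1+O(\sigma^{-3/4})$ on $J(X)$. We take normal coordinates for $\ell_j$ without moving the origin, and we define $n_i$ from $\ell_i$. Then (2.12) holds with $q/K\lesssim\mathcal E_j+\sigma^{-3/4}$. Therefore
$$\mathcal N\lesssim\sigma^{-1-\beta}\tau^{-a-2}\sum_{i\ne j}n_i^a.$$

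Fix a small $\delta_1=\delta_1(p)>0$. Let $I$ be the cone on which all $n_i\le\sigma^{\delta_1}$, and set
$$S_0=\mathbf 1_I\,\psi\sum_{i\ne j}\theta_i\theta_jK_{\ell_i}.$$
This function is homogeneous of degree $-a-2$. We compare it with $\mathbf 1_{t>-1}F_j$.

- On $I$, we have $K_{\ell_i}/K\le C\sigma^{-1+a\delta_1}$. So (2.6) gives $F_j-S_0\lesssim\sigma^{-1-\delta_1}\tau^{-a-2}$.
- Outside $I$, (2.12) gives $F_j\lesssim\sigma^{-1-\delta_1/2}\tau^{-a-2}\sum n_i^{a+1/2}$.
- For $t\le-1$, we have $\varpi\ge cs\ge c\sigma^{1/2}$. So $S_0\mathbf 1_{t\le-1}\lesssim\sigma^{-3/2+a\delta_1}\tau^{-a-2}$.

By Proposition 2.1, on inner regions,
$$q=\mathcal GS_0+\mathbf b\cdot Z+O(\sigma^{-1-\delta_1/3}).$$

**Step 2: The force.** Let $r=e^h$. By (2.8) and (2.13), near the test ball,
$$r^{-1}\phi_j(rY)-\phi_j(Y)=\text{const}+h\,\Gamma_j\cdot y+O(\sigma^{-1-\delta_1/3}),$$
where
$$\Gamma_j=\frac1{a\kappa_0}\int_{\mathcal C_1\cap\{\tau\le e\}}(Z_1^*,Z_2^*,Z_3^*)\,S_0.$$

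Since $X_{s-h}=rX_s$, the velocity $P_j^{X_{s-h}}$ is obtained by fitting a plane to $r^{-1}\phi_j(r\,\cdot)$. The ball and the moments used for this fit differ by $O(\sigma^{-\beta})$ from those at $X_s$. As the function is within $\sigma^{-1}(\log\sigma)^C$ of a plane, this difference changes the fit by $O(\sigma^{-1-\beta/2})$ only. In the rest frame of $P_j$ we thus have
$$P_j^{X_s}-P_j^{X_{s-h}}=-h\,(0,\Gamma_j)+O(\sigma^{-1-\delta}).$$

Let $D_{ij}=d(P_i,P_j)$, and let $e_{ji}=(P_i-\cosh D_{ij}\,P_j)/\sinh D_{ij}$ be the unit vector at $P_j$ pointing to $P_i$. On $I$, up to a relative error $O(\sigma^{-\delta})$,
$$K_{\ell_i}=\kappa_0\,2^a\mu_i^a\,(\tau+e_{ji}\cdot y)^{-a}.$$
The complement of $I$ has measure $O(\sigma^{-\delta_1})$ in $\mathcal C_1\cap\{\tau=1\}$. For a unit vector $e$, the integrand in
$$\int_{|y|<1}\frac{y\,(1-|y|^2)^{a-1}}{(1+e\cdot y)^a}\,dy=-\frac{2^{a+1}\pi}{(a+1)(a+2)}\,e$$
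belongs to some $L^{p'}$ with $p'>1$. By Hölder's inequality, after decreasing $\delta$,
$$-\Gamma_j=c_*\sum_{i\ne j}\theta_i\theta_je^{-aD_{ij}}e_{ji}+O(\sigma^{-1-\delta}).\tag{2.16}$$

**Step 3: Linearization.** By (2.4), the terms of (2.16) with $i,j\ge1$ are $O(\sigma^{-2})$.

For $j\ge1$, the matrices $e^{-\zeta}B_j^{\pm1}$ are polynomials in $e^{-\zeta}$. Hence $e^{D_{0j}-\zeta}$, $B_j^{-1}e_{j0}$ and $B_0^{-1}e_{0j}$ are smooth functions of $(\xi,e^{-\zeta})$ near $(0,0)$. At $(0,0)$ we have
$$e^{D_{0j}-\zeta}=1,\qquad B_j^{-1}e_{j0}=-(0,\omega_j),\qquad e_{0j}=\varrho_j(1,\omega_j)-\bar P_0.$$
Moreover $c_*e^{-a\zeta}=1/(a\sigma)=d\zeta/ds$. Taking the motion of the frames into account, we obtain
$$\xi(s)-\xi(s-h)=\frac h\sigma\,\mathcal F\big(\xi(s),e^{-\zeta}\big)+O(\sigma^{-1-\delta})$$
with $\mathcal F$ smooth.

We have $\mathcal F(0,0)=0$. Indeed, for $j\ge1$ the force cancels the motion of $B_j$, and for $j=0$ the total force vanishes by (2.3). So (2.15) holds with $\mathcal A=\partial_\xi\mathcal F(0,0)$, if $\delta\le1/a$. ∎

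### 2.5. The topological argument

Fix $0<\eta\le\frac18\min(\beta,\delta)$ such that $\mathcal A+\eta$ has no eigenvalue on the imaginary axis. Let $\Pi_+$ and $\Pi_-$ be its unstable and stable spectral projectors.

**Proposition 2.4 (A solution in the light cone).** *For large $s_0$, the initial planes can be chosen so that $X_s$ is admissible for all $s\ge0$.*

*Proof.* We impose $\Pi_-\xi(0)=0$ and use $\mathbf y=(\Pi_+\xi(0),\nu(0))$ as the parameter. Let $\mathcal V$ be the set of pairs $(S,\mathbf y)$, with $S\ge0$, for which $X_S$ is admissible with strict inequalities in (2.9) and (2.10). This set is relatively open, and bounded in $\mathbf y$. On its closure, $X_S$ is admissible and the map
$$\Psi(S,\mathbf y)=\big(\Pi_+\xi(S),\,\nu(S)\big)$$
is continuous. We claim that every zero of $\Psi$ in $\overline{\mathcal V}$ lies in $\mathcal V$.

At such a zero, (2.10) is strict by Proposition 2.2(iii), since $\phi_j(X_S)\ge ce^{-S}$ and $M>1/a$. Iterating (2.14) backwards from $\nu(S)=0$ gives $|\nu(s)|\le C\sigma^{-1}(\log\sigma)^C<\sigma^{-3/4}$.

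It remains to bound $\xi$. Let $s_1$ be the smallest of the numbers $S,S-1,\dots$ which is at least $2\sqrt{s_0}$. If there is none, let $s_1=S$. By (2.14), $\xi$ varies by at most $s_0^{-1/4}$ on $[0,s_1]$.

On $[s_1,S]$, let $\tilde\xi$ be the piecewise affine interpolant of $\xi$ at these numbers, and let $z=\sigma^\eta\tilde\xi$. By (2.9), (2.14) and (2.15),
$$\frac{dz}{d\log\sigma}=(\mathcal A+\eta)z+O(s_0^{-\eta}),\qquad\Pi_-z(s_1)=O(s_0^{-\eta}),\qquad\Pi_+z(S)=0.$$
Integrating $\Pi_-z$ forwards and $\Pi_+z$ backwards, we get $|z|\le Cs_0^{-\eta}$. With (2.14), this gives $|\xi|<\sigma^{-\eta}$ on $[0,S]$, and proves the claim.

By homotopy invariance, the degree of $\Psi(S,\cdot)$ at $0$ on the section of $\mathcal V$ does not depend on $S$. It equals 1, because $\Psi(0,\mathbf y)=\mathbf y$ and $(0,0)\in\mathcal V$. So $\Psi(S,\cdot)$ has a zero $\mathbf y_S$ for every $S$. Any limit point of $\mathbf y_S$ as $S\to\infty$ is suitable. ∎

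## 3. Behavior of the solution outside the light cone

From now on, $s_0$ and the solution of Proposition 2.4 are fixed. We locate the solitons near the origin, and then estimate the gradient of $u$.

Let $\Omega$ be the set of admissible points with $|x|<C_*|t|$ for which (2.10) is strict. It is an open past set relative to $\{t\ge-1\}$. All points of $\overline\Omega\setminus\{0\}$ are admissible. By Proposition 2.2(iii), $\Omega$ contains $J(0)\cap\{-1\le t<0\}$. We set $\Phi=\min_{j\ge1}\phi_j$.

### 3.1. Position of the solitons

**Lemma 3.1.** *For $X\in\overline\Omega\setminus\{0\}$ close to the origin,*
$$\phi_j(X)=\bar\ell_j(X)+O\big(\sigma^{-\eta}|B_j^{-1}X|\big).\tag{3.1}$$
*Moreover, $\phi_0(X)\asymp|t|$. If $X\in\partial\Omega$, then $\Phi(X)\asymp\sigma^{-M}|t|$.*

*Proof.* Let $R=|B_j^{-1}X|$ and $X'=X-4R\bar P_j$. Let $X''$ be the point of the negative time axis with $|B_j^{-1}X''|=R/2$. Then $X'\in J(X)\cap J(X'')$, and the times of these three points agree up to factors $\sigma^{\pm C}$.

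Apply Proposition 2.2(ii) at $X$ and at $X''$, and use (2.9) at $X''$. This gives $L_j^X/\bar\ell_j=1+O(\sigma^{-\eta})$ on $J(X')$. Both functions are affine, so they differ by $O(\sigma^{-\eta}R)$ at $X$. Since $\phi_j(X)=L_j^X(X)(1+O(\sigma^{-\beta}))$, we obtain (3.1).

For $j\ge1$,
$$\bar\ell_j(X)=\cosh\zeta_j\,(\tanh\zeta_j\ \omega_j\cdot x-t),\qquad|B_j^{-1}X|\le C\big(|\bar\ell_j(X)|+e^{-\zeta}|X|+|x_j^\perp|\big).\tag{3.2}$$
As $\phi_j>0$, it follows that $t\le T_\infty(x)+o(|t|)$. In particular $|x|<C_*|t|$.

By (2.3), $\bar\ell_0(X)=\frac1k\sum_j\varrho_j(\omega_j\cdot x-t)$. All the terms are at least $-o(|t|)$, and one of them is at least $c|t|$. Hence $\phi_0\asymp|t|$.

Finally, let $X\in\partial\Omega$. Then equality holds in (2.10) at some $Y\in J(X)$. By Proposition 2.2(iii), it is the lower bound which is attained, $t_Y\ge2t_X$, and $\phi_j(X)\le2\phi_j(Y)$. The index $j$ is not $0$, since $\phi_0\asymp|t|$. ∎

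### 3.2. An estimate on the gradient

**Lemma 3.2.** *Let $X\in\overline\Omega\setminus\{0\}$ be close to the origin. For causal $V$, and with $v_j=\langle\bar P_j,V\rangle$,*
$$\Big|\partial_Vu-a\kappa_0\sum_{j=0}^k\theta_jv_j\phi_j^{-a-1}\Big|\le C\sigma^{-\eta}\sum_{j=0}^kv_j\phi_j^{-a-1}\quad\text{at }X.$$

*Proof.* Set
$$\Theta_j=\sum_{i=0}^kv_i(\phi_i+\phi_j)^{-a-1},\qquad B(X)=1+\sup_{J(X)}\ \sup_{j,V}\frac{|\partial_Vu_j|}{\Theta_j}.$$
The quantity $B(X)$ is bounded as long as $X\in\overline\Omega$ stays away from the origin.

Fix $j$, take normal coordinates for $L_j^X$, and let $q=u_j-K$. From now on $v_i$ denotes its value at $X$. By (2.2), its values on $J(X)$ are $\lesssim v_i$, and $\mu_iv_i\le Cv_j$. Differentiating (2.7) gives
$$\partial_Vq=H+\Box^{-1}(\psi\,\partial_Vq+S),\qquad S=(pu_j^{p-1}-\psi)\,\partial_Vu_j+\mathbf 1_{t>-1}\sum_i\partial_iF_j\,\partial_Vu_i.$$

The term $H$ comes from the jump of the source at $t=-1$. In the original units it is $O(V^0)$, and it vanishes for $t\le-1$. In normal coordinates, this gives $|H|\le\sigma^C|t_X|\,v_j\tau^{-a}\le\sigma^{-1}v_j\tau^{-a}$.

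Next, $\Theta_j\lesssim\tau^{-a-1}(v_j+\sum_{i\ne j}v_im_i^{a+1})$. On the support of $F_j$ we have $\phi_j\le C\phi_i$. There, for $i\ne j$,
$$\Theta_i\lesssim\tau^{-a-1}\Big(v_jm_i^{a+1}+\sum_{i'\ne j}v_{i'}m_{i'}^{a+1}\Big).$$
With (2.5), we get
$$S\lesssim B\,\tau^{-a-3}\Big(\sigma^{-\beta}v_j+\sum_{i\ne j}\big(v_j\mu_i^an_i^a+v_i\mu_i^{a+1}n_i^{a+1}\big)\Big).$$
Proposition 2.1, applied to $\partial_Vq-H$, yields
$$\partial_Vq-\mathbf b\cdot Z\lesssim B\,\tau^{-a}\Big(\sigma^{-\beta}v_j+\sum_{i\ne j}v_i\mu_i^{a+1}n_i^a\Big).$$

If $n_i\le\mu_i^{-1/2}$, then $v_i\mu_i^{a+1}n_i^a\le C\mu_i^{a/2}v_j$. Otherwise $\mu_in_i\le2m_i$, and the same term is at most $C\mu_i^{1/2}v_im_i^{a+1}$. So, where $\tau$ is bounded,
$$|\partial_Vq-\mathbf b\cdot Z|\le B\sigma^{-\beta}(\log\sigma)^C\,\Theta_j.$$

On the test ball, $\Theta_j\le Cv_j$. For a smooth $\varphi$ supported there,
$$\Big|\int\varphi\,\partial_Vq\Big|=\Big|\int q\,\partial_V\varphi\Big|\le C_\varphi\,\sigma^{-\beta}v_j.$$
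Hence $|\mathbf b|\le B\sigma^{-\beta}(\log\sigma)^Cv_j$, and therefore
$$|\partial_Vu_j-\partial_VK_{L_j^X}|\le B(X)\,\sigma^{-\beta}(\log\sigma)^C\,\Theta_j\quad\text{at }X.\tag{3.3}$$

Near the origin, this gives $|\partial_Vu_j|/\Theta_j\le C+\frac12B(X)$ at $X$. Taking the supremum over the past of a given point shows that $B$ is bounded. The lemma now follows from (3.3), since $|\xi_j|\le C\sigma^{-\eta}$ and $\Theta_j\le\sum_iv_i\phi_i^{-a-1}$. ∎

## 4. The geometry of the blow-up surface

The function $\sum_j\theta_jK_{L_j^0}$ is smooth near $\{-1\}\times\overline{B(0,1)}$. We cut off its data outside a neighborhood of this ball, and we call $u$ the corresponding solution of (1.1). If $X$ is close to the origin, then $u=\sum_j\theta_ju_j$ on $J(X)\cap\overline\Omega\setminus\{0\}$.

It remains to study $u$ on
$$\mathcal U=(D_u\cap\{t<0\})\setminus\Omega,$$
which contains the region where the solitons of adjacent faces collide. We prove that $u$ is monotone there, deduce the regularity of $T$, and conclude.

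### 4.1. Monotonicity above $\Omega$

As $X\to0$, the set $J(X)\cap\mathcal U$ shrinks to the origin. Every backward null ray from $X\in\mathcal U$ leaves $\mathcal U$ at a point $X'\in\partial\Omega$, and then remains in $\Omega$.

We consider two cases:

- $g=u$, with $U=|u|^{p-1}$ and $\epsilon=0$;
- $g=\partial_Vu$ with $|V|\le3$, with $U=p|u|^{p-1}$ and $\epsilon=1$.

In both cases, Duhamel's formula reads
$$g=A_g+\Box^{-1}(\mathbf 1_{\mathcal U}\,Ug),\qquad A_g=\Box^{-1}(\mathbf 1_\Omega\,Ug)+O(1).\tag{4.1}$$
Since $U\ge0$, iteration of (4.1) shows that $g(X)>0$ if $A_g>0$ on $J(X)\cap\mathcal U$.

**Lemma 4.1 (Integration along the rays).** *Let $C_1$ be given, and let $M$ be large in terms of $C_1$ and $p$. Let $X\in\mathcal U$ be close to the origin. Suppose that on each backward null ray from $X$, beyond $X'$ and within a fixed neighborhood of the origin,*
$$Ug\ge-\sigma'^{\,C_1}|t|^{-a-2-\epsilon},\qquad\text{and}\qquad Ug\ge\sigma'^{\,-C_1}\Phi^{-a-2-\epsilon}\ \text{ wherever }\Phi\le\sigma'^{\,1-M}|t'|.$$
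*Here $t'$ and $\sigma'$ are the values at $X'$. Then $A_g(X)>0$.*

*Proof.* Let $\lambda'$ be the parameter of $X'$ in (2.1), and let $\lambda_0=\sigma'^{\,-1/a}\Phi(X')$. By Lemma 3.1, $\Phi(X')\asymp\sigma'^{\,-M}|t'|$. By Proposition 2.2(ii), $\Phi\le C\Phi(X')$ for $\lambda'\le\lambda\le\lambda'+\lambda_0$. This interval contributes to $\int Ug\,\lambda\,d\lambda$ at least
$$c(\lambda'+\lambda_0)\lambda_0\,\sigma'^{\,-C_1}\Phi(X')^{-a-2-\epsilon}\ \ge\ c(\lambda'+|t'|)\,|t'|^{-a-1-\epsilon}\,\sigma'^{\,Ma-C_1-2/a}.$$
The rest of the ray contributes at least
$$-C(\lambda'+|t'|)\,|t'|^{-a-1-\epsilon}\,\sigma'^{\,C_1}-C.$$
If $Ma>2C_1+2/a$, the sum tends to $+\infty$ as $X\to0$, uniformly over the rays. ∎

In the applications below, $C_1$ depends only on $p$. This fixes $M$.

For small $x\ne0$, let $t_\Omega(x)$ be the time at which the vertical line over $x$ leaves $\Omega$. Then $-|x|\le t_\Omega(x)\le-|x|/C_*$.

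**Proposition 4.2.** *Near the origin, on $\mathcal U$, we have $u>0$, $A_u>0$, and*
$$\partial_{(1,e)}u>0\quad\text{for }|e|\le1+\sigma^{-3/a},\tag{4.2}$$
$$T(x)-t\le Cu^{-1/a}\le C\sigma^{-M}|x|.\tag{4.3}$$
*For small $x\ne0$, $u(t,x)\to+\infty$ as $t\uparrow T(x)$. Near such a point, $T$ is Lipschitz with constant $1-c|\log|x||^{-3/a}$. In particular, $x$ is non-characteristic.*

*Proof.* Consider first the points of $\overline\Omega$ near the origin. For $V=(1,e)$ with $|e|\le1$ and $j\ge1$, we have $ce^{-\zeta}\le v_j\le Ce^\zeta$. Recall also that $\phi_0\asymp|t|$. Where $\Phi\le\sigma^{-1/a}|t|$, Lemma 3.2 therefore gives
$$u\asymp\Phi^{-a},\qquad\partial_Vu\ge ce^{-\zeta}\Phi^{-a-1},\qquad|\nabla_{t,x}u|\le Ce^\zeta\Phi^{-a-1}.$$
By the third bound, the second one persists for $|e|\le1+\sigma^{-3/a}$. Where $\Phi\ge\sigma^{-1/a}|t|$, we have $|Ug|\le\sigma^{C_1}|t|^{-a-2-\epsilon}$.

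Since $\sigma$ does not increase towards the past, Lemma 4.1 applies at all points of $J(X)\cap\mathcal U$. This proves $A_u>0$, $u>0$ and (4.2).

Let $X$ and $X+2he_0$ lie in $\mathcal U$. For $\lambda\le h$, the point $X+2he_0-\lambda(1,\omega)$ is in the future of $X$. By (4.1) and (4.2),
$$u(X+2he_0)\ge\tfrac12h^2u(X)^p.$$
So $u$ doubles within a time $4u^{-1/a}$. Summing these times gives the first inequality in (4.3). The second one holds at $t=t_\Omega(x)$ by Lemma 3.1, and at later times by monotonicity. In particular $T(x)<0$.

Suppose that $u(t,x)$ stays bounded as $t\uparrow T(x)$. By (4.2), $u$ is then bounded in the interior of $J(T(x),x)$, so it extends beyond the vertex of this cone. This is impossible.

Therefore, near $x$, the level sets $\{u=\Lambda\}$ with $\Lambda$ large are graphs of $C^1$ functions $T_\Lambda$, which converge to $T$. By (4.2),
$$|\nabla T_\Lambda|=|\nabla u|/\partial_tu\le(1+\sigma^{-3/a})^{-1}.$$
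This gives the Lipschitz bound. ∎

### 4.2. Regularity and profile outside the origin

The next result is a local version of the theorem of Caffarelli and Friedman [3]. Their hypotheses involve higher derivatives of the data, so we give a direct proof.

**Proposition 4.3.** *If $x_*\ne0$ is small, then $T$ is $C^1$ near $x_*$, and $w_{x_*}(\cdot,s)\to\kappa(\nabla T(x_*),\cdot)$ uniformly on $\{|y|\le1\}$.*

*Proof.* Let $X_*=(T(x_*),x_*)$ and $d_T=T(x)-t$. The constants may depend on $x_*$, but they are locally uniform in $x_*$. Near $X_*$, the terms $A_g$ are bounded. Along backward null rays from $X$, locally, $d_T\asymp d_T(X)+\lambda$.

**Step 1: The blow-up rate.** By (4.2), $\partial_t(u^p)\asymp-\partial_\lambda(u^p)$ on the part $0\le\lambda\le\lambda_\omega$ of each ray which lies in $\mathcal U$. Integrating by parts in (4.1), we get
$$cI-C\le\partial_tu\le CI+C,\qquad I=\int_{S^2}\int_0^{\lambda_\omega}u^p\,d\lambda\,d\omega.$$
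Split $I$ at $\lambda=R$. By monotonicity and $A_u>0$, we have $I\le C(Ru^p+u/R)$. Taking $R=u^{-1/a}$ gives $\partial_tu\le Cu^{1+1/a}$, and hence $u^{-1/a}\le Cd_T$. Together with (4.3) and the formula for $I$, this shows that
$$u\asymp d_T^{-a},\qquad\partial_tu\asymp d_T^{-a-1}\qquad\text{on }D_u\cap B_{r_0},\tag{4.4}$$
for a small $r_0$. Here $B_r$ denotes the ball of radius $r$ about $X_*$.

**Step 2: Decay of the oscillation.** Fix a unit vector $e$, and let $h=\partial_eu/\partial_tu\in[-1,1]$. Let $O(r)$ be the oscillation of $h$ on $D_u\cap B_r$ for $r\le r_0$. Set $O(r)=2$ for $r>r_0$.

Let $\mathcal L_r=D_u\cap B_{r_0}\cap\{d_T<2r\}$. The points of $\mathcal L_r$ which are in the past of $D_u\cap B_r$ lie in $B_{C_2r}$, for some $C_2\ge1$. Let $Q$ be the ball of radius $r$ about $X_*-C_3re_0$. We take $C_3$ so large that, for all $X\in B_{C_2r}$ and $Y\in Q$:

- $Y$ lies in the interior of $J(X)$;
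- the backward null cone of $X$ meets the forward null cone of $Y$ only within $\Sigma=(D_u\cap B_{2C_3r})\setminus\mathcal L_r$.

Let $R=K_0r\le r_0$, with $K_0\ge4C_3$. Of the two functions
$$g=\big(h-\inf_{B_R}h\big)\partial_tu\qquad\text{and}\qquad g=\big(\sup_{B_R}h-h\big)\partial_tu,$$
one satisfies $\int_Qg\ge cO(R)r^{3-a}$. This function is a directional derivative of $u$. It is nonnegative on $B_R$, and $g\ge-O(\lambda)\partial_tu$ on $B_\lambda$ for $R\le\lambda\le r_0$. By (4.4), on $D_u\cap B_{R/2}$,
$$g\ge-\mathcal T+\Box^{-1}(\mathbf 1_{B_R}Ug),\qquad\mathcal T=C\int_R^\infty O(\lambda)\lambda^{-a-2}d\lambda.$$

We use this inequality twice. On $\Sigma$, we keep only the contribution of $Q$. On $B_{C_2r}$, we keep those of $\Sigma$ and $\mathcal L_r$. We have $U\asymp r^{-2}$ on $\Sigma$ and on $Q$, and the kernel of $\Box^{-2}$ equals $\frac1{8\pi}$ in the solid cone. So, on $D_u\cap B_{C_2r}$,
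$$g\ge cO(R)r^{-a-1}-C\mathcal T+\Box^{-1}(\mathbf 1_{\mathcal L_r\cap B_R}Ug).$$
On the same set, (4.4) gives
$$\partial_tu\le Cr^{-a-1}+\Box^{-1}(\mathbf 1_{\mathcal L_r\cap B_R}U\partial_tu).$$
By positivity, $g\ge(cO(R)-Cr^{a+1}\mathcal T)\,\partial_tu$ on $D_u\cap B_r$. Hence, with constants independent of $K_0$,
$$O(r)\le(1-c)\,O(K_0r)+Cr^{a+1}\int_{K_0r}^\infty O(\lambda)\lambda^{-a-2}d\lambda.$$

Choose $K_0$ large, then $\vartheta>0$ small, so that $(1-c)K_0^\vartheta+CK_0^{\vartheta-a-1}/(a+1-\vartheta)\le1$. An induction on the scales gives $O(r)\le Cr^\vartheta$. Consequently $\nabla T_\Lambda=-\nabla u/\partial_tu$ converges locally uniformly as $\Lambda\to\infty$, and $T$ is $C^1$.

**Step 3: The profile.** Let $d=\nabla T(x_*)$. By (4.4), the functions $r^au(X_*+r\,\cdot)$ are locally equi-Lipschitz in the half-space $\{z:=d\cdot x-t>0\}$ as $r\to0$. By Step 2, any limit $v$ depends only on $z$. It satisfies $(1-|d|^2)v''=v^p$ and $v\asymp z^{-a}$. Therefore $v=\kappa_0(1-|d|^2)^{a/2}z^{-a}$. ∎

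### 4.3. Conclusion of the proof of Theorem 1

The open cone lies in $D_u$, and $T(x)<0$ for small $x\ne0$. So $T(0)=0$.

**The expansion of $T$.** At $X=(t_\Omega(x),x)$ we have $\sigma=l+O(1)$. All the $\phi_i$ are positive there, and one of them is $O(\sigma^{-M}|x|)$. By (3.1), (3.2) and (4.3),
$$T(x)=\min_{1\le i\le k}\Big\{\tanh\zeta_i\ \omega_i\cdot x+O\big(\sigma^{-\eta}(e^{-2\zeta}|x|+e^{-\zeta}|x_i^\perp|)\big)\Big\}.$$
Let $x\in\Sigma_j$. If the minimum is attained at some $i\ne j$, then $0\le(\omega_i-\omega_j)\cdot x\le o(|x|)$. This forces $|x_j^\perp|\ge c|x|$, and also $T(x)=\omega_j\cdot x+o(e^{-\zeta}|x|)$. In all cases, (2.4) gives the first expansion in (B).

**Part (A).** We have $T(-r\omega_1)=-r+o(r)$, so the origin is characteristic. The rest of (A) is contained in Propositions 4.2 and 4.3.

**The expansion of $\nabla T$.** Let $x/|x|$ stay in a compact subset of the interior of $\Sigma_j$, and let $X=(t,x)\in\mathcal U$. For $Y=(t_Y,x_Y)\in J(X)\cap\mathcal U$, the Lipschitz bound of Proposition 4.2 and (4.3) give
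$$c\,\sigma(Y)^{-3/a}\min(t-t_Y,|t_Y|)\le T(x_Y)-t_Y\le C\sigma(Y)^{-M}|t_Y|.$$
For $M$ large, it follows that $|Y-X|=o(|x|)$.

Take $V$ with $|B_j^{-1}V|=1$ and $\langle\bar P_j,V\rangle\ge\sigma^{-\eta/2}$. We apply Lemma 3.2 to the causal vectors $V+2\bar P_j$ and $2\bar P_j$. In $\overline\Omega$, within a distance $c|x|$ of $X$, (3.1) gives $\phi_i\ge c|t|$ for all $i\ne j$. Hence, there,
$$\partial_Vu\ge c\sigma^{-\eta/2}\phi_j^{-a-1}-\sigma^{C_1}|t|^{-a-1}.$$
Further down the rays, all the $\phi_i$ are at least $ce^{-\zeta}|t|$, by Proposition 2.2(ii) and (iii). So Lemma 4.1 applies to $V/|V|$ at all points of $J(X)\cap\mathcal U$, and $\partial_Vu(X)>0$.

Since this holds for all such $V$, the point of $\mathbb H$ proportional to $(\partial_tu,-\nabla u)(X)$ is within $C\sigma^{-\eta/2}$ of $\bar P_j$. Letting $t\uparrow T(x)$, the same holds for the point proportional to $(1,\nabla T(x))$. Therefore $\nabla T(x)-\tanh\zeta_j\,\omega_j$ is $o(e^{-2\zeta})$ along $\omega_j$, and $o(e^{-\zeta})$ orthogonally to it. This completes (B).

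**Part (C).** In the light cone of the origin, $|B_j^{-1}X|\le\sqrt2\,\bar\ell_j(X)$. So (3.1) gives $u_j=(1+o(1))K_{\bar\ell_j}$ there. With (2.2) and (2.4), this is (C)(i). Item (C)(ii) is Proposition 4.3. ∎

## 5. Hyperplanes of odd symmetry

In this section we prove Theorem 2. Here $\alpha>0$, and the equation in similarity variables is
$$\partial_s^2w=\frac1\rho\operatorname{div}\big(\rho\nabla w-\rho(y\cdot\nabla w)y\big)-a(a+1)w+f(w)-(2a+1)\partial_sw-2y\cdot\nabla\partial_sw.\tag{5.1}$$
We use the Hardy inequality $\int w^2\frac{\rho}{1-|y|^2}\le C\|w\|_{\mathcal H_0}^2$ of [13, Appendix B].

**Proof of (i).** View the unit ball as the Klein model of the hyperbolic space $\mathbb H^N$, and set $v=(1-|y|^2)^{a/2}w$. By the Hardy inequality, $v\in H^1(\mathbb H^N)$. It solves
$$-\Delta_{\mathbb H}v+\mu v=f(v),\qquad\mu=a(a+1-N).$$
The operator on the left is coercive, because $\mu+\frac{(N-1)^2}4=\alpha^2>0$. Since $p$ is Sobolev subcritical, local elliptic estimates show that $v$ is $C^2$ and tends to $0$ at infinity.

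The function $v$ is odd with respect to a totally geodesic hyperplane $\Pi$. Let $g_h$ be the translations along the geodesic orthogonal to $\Pi$ at the center of the ball, and let $\mathcal K$ be their Killing field.

The quotient $v_h=(v\circ g_h-v)/h$ solves $(-\Delta_{\mathbb H}+\mu)v_h=U_hv_h$. For $|h|\le1$, the potentials $U_h$ are uniformly bounded, and uniformly small outside a fixed ball. By coercivity, $\|v_h\|_{H^1}$ is controlled by the $L^2$ norm of $v_h$ on this ball, so it is bounded. Hence $\mathcal Kv\in H^1$.

The vector field
$$(\mathcal Kv)\nabla v-\Big(\frac12|\nabla v|^2+\frac\mu2v^2-\frac{|v|^{p+1}}{p+1}\Big)\mathcal K$$
is divergence free. We integrate it on one side of $\Pi$ against a cut-off $\chi(r-R)$, where $r$ is the distance to the center. Since $|\mathcal Kr|\le1$ and $\mathcal Kv\in L^2$, the cut-off terms vanish as $R\to\infty$. We are left with
$$\int_\Pi(\partial_nv)^2\,\mathcal K\cdot n=0,\qquad\text{where }\mathcal K\cdot n\ge1.$$
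So both Cauchy data of $v$ vanish on $\Pi$. By unique continuation, $v=0$.

**Proof of (ii).** Suppose that a point $x_0$ of the hyperplane is non-characteristic, and let $w=w_{x_0}$. We use three known facts.

- For large $s$, $(w,\partial_sw)$ is bounded in $H^1\times L^2(|y|<1)$ [14, Theorem 1.6].
- The Lyapunov functional of [2], which is then bounded, has derivative $-2\alpha\int(\partial_sw)^2\frac\rho{1-|y|^2}$.
- The norm of $(w,\partial_sw)$ in $\mathcal H_0\times L^2_\rho$ is bounded below by a positive constant [19, Corollary 3.2].

By the first two facts, the dissipation integrated over $[s,s+1]$ tends to $0$. The translates $w(\cdot,s+\cdot)$ are precompact in $L^{p+1}(\{|y|<1\}\times(0,1))$. Their limits as $s\to\infty$ are odd stationary solutions in $\mathcal H_0$, so they vanish by (i).

Now multiply (5.1) by $\chi(s'-s)\,w\rho$, where $0\le\chi\in C_c^\infty(0,1)$, and integrate by parts in $y$ and $s'$. All the terms containing $\partial_sw$ tend to $0$, by the Cauchy–Schwarz and Hardy inequalities. The nonlinear term also tends to $0$. We obtain $\int\chi(s'-s)\|w(s')\|_{\mathcal H_0}^2\,ds'\to0$. Since the dissipation tends to $0$ as well, this contradicts the third fact. ∎

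## Appendix. Proof of the linear estimate

We prove Proposition 2.1, first for bounded sources and then for concentrated ones.

**Step 1: The Green function.** The Riemann function of $\partial_t^2-\partial_{x_1}^2-(a+1)(a+2)t^{-2}$ is the Legendre function $\mathsf P_{a+1}(z)$, with $z$ as below [5]. The three-dimensional kernel is obtained from the one-dimensional kernel by applying $-\frac1{2\pi r}\partial_r$. So the retarded inverse of $\Box-\psi$ is $\Box^{-1}$ plus the operator with kernel
$$\mathsf R(Y,Y')=\frac{\mathsf P_{a+1}'(z)}{4\pi\tau\tau'}\,\mathbf 1_{Y'\in J(Y)},\qquad z=\frac{\tau^2+\tau'^2-|y-y'|^2}{2\tau\tau'}.$$
For $z\ge1$, we have $\mathsf P_{a+1}'(z)=2^{-a}c_*z^a+O(z^{a-2})$.

Let $\gamma_0=\frac12\min(a,1)$. For $Y\in\mathcal C_1$, we claim that
$$\int_{|y'|\le\tau'}|\mathsf R(Y,Y')-Z(Y)\cdot Z^*(Y')|\,dy'\le C\tau^{-a}\tau'^{\,a+1}\min\big(1,(\tau/\tau')^{\gamma_0}\big).\tag{A.1}$$
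For $\tau'<\tau$ this is clear, since $\mathsf R=0$. For $\tau'\ge\tau$, we pass from $\mathsf R$ to $Z\cdot Z^*$ by three replacements. Their costs in $L^1(dy')$ are measured relative to $\tau^{-a-1}\tau'^{\,a+2}$.

- Replacing $\mathsf P'_{a+1}(z)\mathbf 1_{z\ge1}$ by $2^{-a}c_*z_+^a$ costs $C(\tau/\tau')^{a+1}\int_0^{\tau'/\tau}(1+z)^{a-2}dz$.
- Replacing $(\tau^2+\tau'^2-|y-y'|^2)_+^a$ by $(\tau'^2-|y-y'|^2)_+^a$ costs $C(\tau/\tau')^2$.
- Replacing the last function by its first-order Taylor polynomial at $y=0$ costs $C(\tau/\tau')^{1+\gamma_0}$. Indeed, the gradient of $(1-|y'|^2)_+^a$ is $\gamma_0$-Hölder in $L^1$.

Each cost is $O((\tau/\tau')^{1+\gamma_0})$, which proves (A.1).

Define
$$\mathcal GS(Y)=\Box^{-1}S(Y)+\int_{\mathcal C_1}\big(\mathsf R(Y,Y')-Z(Y)\cdot Z^*(Y')\big)S(Y')\,dY'.$$
Identity (2.8) follows by scaling. By (A.1), for $0<\gamma\le\gamma_0/2$,
$$|S|\le\tau^{-a-2+\gamma}\quad\Longrightarrow\quad|\mathcal GS|\le C\gamma^{-1}\tau^{-a+\gamma}.\tag{A.2}$$

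**Step 2: Representation of the solutions.** Let $q=\Box^{-1}(\psi q+S)$ on $J(X)$, with $|q|+\tau^2|S|\le C\tau^{-a+\gamma}$ and $\gamma\le\gamma_0/4$. Extend $S$ to $\mathcal C_1$ with the same bound. We claim that $q=\mathcal GS+\mathbf b\cdot Z$ for some $\mathbf b$.

Let $h_R=\Box^{-1}(\mathbf 1_{\tau>R}(\psi q+S))$. For $\tau\le R$, we have $h_R=O(R^{-a+\gamma})$. The function $q-h_R$ is the retarded solution for $\Box-\psi$ with source $\mathbf 1_{\tau\le R}(S+\psi h_R)$. So it equals $\mathcal G$ applied to this source, plus a combination of the components of $Z$.

This source differs from $S$ by $O(R^{-\gamma}\tau^{-a-2+2\gamma})$. Letting $R\to\infty$ and using (A.2), we see that $q-\mathcal GS$ is a pointwise limit of such combinations. The claim follows.

**Step 3: Concentrated sources.** All the velocities are future timelike. So, for $0<\vartheta<b$, every term in the expansion of $\Box\big(\tau^{\vartheta-b}(\tau+L_i)^{-\vartheta}\big)$ is positive. Keeping only the cross term gives
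$$\Box(\tau^{-b}m_i^\vartheta)\ge\vartheta(b-\vartheta)\,\mu_i^{-1}\,\tau^{-b-2}m_i^{\vartheta+1}.$$
Also, $\Box\tau^{-b}=b(b+1)\tau^{-b-2}$. By positivity of $\Box^{-1}$,
$$\Box^{-1}(\tau^{-b-2}n_i^{\vartheta+1})\le\frac{C}{\vartheta(b-\vartheta)}\,\tau^{-b}n_i^\vartheta.\tag{A.3}$$
Since $n_i\le\sigma^C$, the choice $\vartheta=1/\log\sigma$ gives
$$\Box^{-1}(\tau^{-b-2}n_i)\le C\log\sigma\ \tau^{-b}.\tag{A.4}$$

Estimates (A.2)–(A.4) remain valid with the weight $\varpi$, in the sense of $\lesssim$. To see this at a point where $\tau=\tau_1$, let $\gamma'=(\log\sigma+\log\tau_1)^{-1}$. Then
$$\varpi^m\le C\gamma'^{-m}\tau^\gamma,\qquad\gamma=\gamma'+m\sigma^{-\beta}.$$
We apply (A.2) with this $\gamma$, and (A.3), (A.4) with $b-\gamma$ in place of $b$. Since $\tau_1^{\gamma'}\le e$, only a power of $\varpi$ is lost.

**Step 4: Conclusion.** Let $g_0=\Box^{-1}S$ and $g_{m+1}=\Box^{-1}(\psi g_m)$. By Step 3,
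$$g_m\lesssim\sum A\,\tau^{-b}n_i^{(\vartheta-1-m)_+}.$$
So $g_m\lesssim\sum A\,\tau^{-a}$ for some fixed $m$. The function $\tilde q=q-g_0-\dots-g_m$ satisfies
$$\tilde q=\Box^{-1}(\psi\tilde q+S_0+\psi g_m).$$
By Step 2, $\tilde q=\mathcal GS_0+\mathcal G(\psi g_m)+\mathbf b\cdot Z$, where $g_m$ is extended by $0$ outside $J(X)$. By (A.2), $\mathcal G(\psi g_m)\lesssim\sum A\,\tau^{-a}$. This proves Proposition 2.1. ∎
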